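# Makar-Limanov's conjecture for complex noetherian domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finitely generated noetherian domain over $\mathbb C$, or over any uncountable algebraically closed field. We prove that either $A$ satisfies a polynomial identity or its quotient division ring contains the group algebra of a free group of rank two. More generally, let $D$ be a finitely generated division ring with uncountable center and no subfield of infinite transcendence degree over that center. Then $D$ either is algebraic over its center or contains such a group algebra. The free generators can be chosen symmetric for any given involution. We also prove a conjecture of Ferreira, Gonçalves and Sánchez on locally indicable groups, over uncountable fields of characteristic zero.

## 1. Introduction

Throughout, $D$ is a division ring with center $Z$, and $C(S)$ is the centralizer in $D$ of a subset $S$. We call $D$ *finitely generated* if it is generated as a division ring by $Z$ and a finite set. It is *left algebraic* over a division subring $K$ if every $b\in D$ satisfies a nontrivial relation $\sum c_ib^i=0$ with $c_i\in K$. *Right algebraic* is defined symmetrically.

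Makar-Limanov found a free algebra of rank two in the Weyl skew field [ML1]. He conjectured that every finitely generated $D$ with $[D:Z]=\infty$ contains one [ML2]. Stafford independently formulated a version of this conjecture (see [BR2]). Ferreira, Gonçalves and Sánchez [FGS] asked whether the free generators can be taken symmetric when $D$ has an involution.

A recent preprint [OA] constructs a countable, finitely generated division ring that is algebraic and infinite-dimensional over its center. Such a ring contains no free algebra over its center. Two questions remain. Does the conjecture hold for the quotient rings of noetherian domains? And is algebraicity the only obstruction?

### Previous results

The conjecture is known for several explicit families. These include iterated Ore extensions of PI rings over uncountable fields [BR1] and Ore extensions of fields of characteristic zero [BG]. They also include division rings containing a solvable group that is not locally virtually abelian, when the center is uncountable or has characteristic zero [BG]. The symmetric version was proved for poly-orderable groups in [FGS].

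The strongest general results we know are those of Bell and Rogalski [BR2]. Let $k$ be uncountable and algebraically closed, and write $Q(A)$ for the quotient division ring of an Ore domain $A$.

* If $A$ is a finitely generated non-PI domain over $k$ of Gelfand–Kirillov dimension less than $3$, then $Q(A)$ contains a free algebra of rank two.
* If $\operatorname{char}k=0$ and $A$ is a countably generated noetherian domain over $k$, then $Q(A)$ contains such a free algebra *or is left algebraic over every maximal subfield*.

They left the last alternative as a problem of Kurosh type. Bell, Drensky and Sharifi [BDS] asked whether the quotient ring of a finitely generated non-PI noetherian domain over an algebraically closed field can be left algebraic over a subfield.

### New results

Let $\mathcal F$ be the free group of rank two. We say that $D$ has **property (F)** if

* the group algebra $Z[\mathcal F]$ embeds in $D$ as a $Z$-algebra, and
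* for every involution $*$ of $D$, some such embedding sends both free generators to $*$-symmetric elements.

**Theorem A.** *Let $k$ be an uncountable algebraically closed field of any characteristic, and let $A$ be a countably generated $k$-algebra that is a right noetherian domain. Every division subalgebra of $Q(A)$ that is finitely generated over $k$ either is finite-dimensional over its center or has property (F). In particular, if $A$ is finitely generated and not PI, then $Q(A)$ has property (F).*

This follows from a result with no chain condition.

**Theorem B.** *Let $D$ be finitely generated, with uncountable center $Z$. Suppose that $D$ has no subfield of infinite transcendence degree over $Z$. More generally, it suffices that the centralizer of some finite commuting subset of $D$ is algebraic over its own center. Then $D$ either is algebraic over $Z$ or has property (F).*

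Theorem B applies to the quotient ring of every finitely generated domain of finite Gelfand–Kirillov dimension over an uncountable field (Corollary 5.2). Its proof has two halves.

**Theorem C.** *If $Z$ is uncountable and $D$ does not have property (F), then $D$ is left and right algebraic over the centralizer of every finite commuting subset.*

**Theorem D.** *Let $D$ be finitely generated, with uncountable center $Z$. Let $a_1,\dots,a_r\in D$ commute, and let $K$ be the center of $C(a_1,\dots,a_r)$. If $D$ is left algebraic over $K$, for instance if it is left algebraic over $Z(a_1,\dots,a_r)$, then $D$ is algebraic over $Z$.*

Theorem C strengthens [BR2, Theorem 1.1], which requires algebraicity to fail on both sides and needs an extra hypothesis in characteristic $p$. Theorem D is the main new step. It removes the alternative left open in [BR2], and it answers the question of [BDS] negatively over uncountable algebraically closed fields.

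Finally, we treat the conjecture in [FGS, Remark 3.7]. Let $G$ be a locally indicable group and $k$ a field of characteristic zero. Then $k[G]$ has a Hughes-free division ring of fractions $k(G)$ [JL], and the canonical involution $g\mapsto g^{-1}$ extends to it [FGS, Theorem 2.9].

**Theorem E.** *Let $k$ be an uncountable field of characteristic zero, and let $G$ be a locally indicable group that is not locally virtually abelian. Then $k(G)$ contains a copy of $k[\mathcal F]$ whose free generators are symmetric for the canonical involution.*

We do not treat countable centers, and we do not remove the centralizer hypothesis from Theorem B. Nor do we decide the Kurosh problem over uncountable fields.

### Methods

We take from [BR2] the ideas of adjoining central indeterminates and of turning linear recurrences into algebraicity over centralizers. Our freeness criterion is different: it distinguishes products of resolvents by the uniserial $D[t]$-modules they generate.

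For Theorem D we construct a substitute for the reduced characteristic polynomial on finite-dimensional spaces of matrices over $D$. It is constant along polynomial paths of conjugate matrices, and this forces a certain spectrum to be finite. The approach was suggested by the Motzkin–Taussky analysis of eigenvalues of matrix pencils.

All indeterminates are central, and involutions are extended so as to fix them. An operator is *locally finite* if every vector lies in a finite-dimensional invariant subspace. We use two elementary facts.

**(U)** Let $Z\subseteq\Omega$ be fields with $Z$ uncountable. Given countably many nonzero polynomials in $\Omega[z_1,\dots,z_n]$, there is a point of $Z^n$ at which none vanishes. (Choose the coordinates one at a time.)

**(I)** An injective locally finite operator maps every invariant subspace onto itself.

## 2. Linear algebra over centralizers

The lemmas in this section are standard in substance.

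**Lemma 2.1.** *Let $H$ be a submonoid of $D^\times$. Row vectors $v_1,\dots,v_m\in D^n$ are left linearly independent over $C(H)$ if and only if the $m$ families $(hv_i)_{h\in H}$ are left linearly independent over $D$.*

*Proof.* A relation $\sum x_iv_i=0$ over $C(H)$ gives $\sum x_ihv_i=0$ for all $h\in H$.

Conversely, take a nontrivial relation $\sum x_ihv_i=0$, valid for all $h$, with the fewest nonzero coefficients. Normalize one coefficient to be $1$. For $g\in H$, replace $h$ by $gh$ and multiply on the left by $g^{-1}$. This gives a relation with coefficients $g^{-1}x_ig$. Subtracting and using minimality, we get $x_i\in C(H)$. Now put $h=1$. ∎

Let $H,H'$ be submonoids of $D^\times$ and let $d\in D$. Consider the matrix $(hdh')$, with rows indexed by $h'\in H'$ and columns by $h\in H$. Its left row rank equals its right column rank in $\mathbb N\cup\{\infty\}$. Lemma 2.1 and its mirror image give

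$$
\dim_{C(H)}\sum_{h'\in H'}C(H)\,dh'\;=\;\operatorname{rank}(hdh')\;=\;\dim_{C(H')}\sum_{h\in H}hd\,C(H').\tag{2.1}
$$

The first dimension is a left dimension and the last is a right dimension.

Let $\rho(a,d,b)$ be the rank of the matrix with entry $a^idb^j$ in row $j$ and column $i$, for $i,j\ge0$. It does not change when $D$ is enlarged. If it is infinite, then $a,d,b\neq0$. By (2.1), $\rho(a,d,b)=\infty$ exactly when $d,db,db^2,\dots$ are left independent over $C(a)$.

Note that $D$ is left algebraic over $K$ if and only if every right multiplication is locally finite on the left $K$-space $D$. Indeed, a relation for $dbd^{-1}$ is the same as a relation among the $db^j$.

The next lemma is Amitsur's argument [Am].

**Lemma 2.2.** *Let $k$ be an uncountable central subfield of $D$, and let $K\supseteq k$ be a division subring.*

1. *If $D$ is left algebraic over $K$ and is generated as a division ring by $k$ and a finite set $S$, then $D$ has at most countable left dimension over $K$.*
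2. *If $D$ has at most countable left dimension over $K$, then every $b\in M_m(D)$ acts locally finitely on the left $K$-space of rows $D^m$.*

*Proof.* (1) Let $W$ be the left $K$-span of the words in $S$. The subring $\{x: Wx\subseteq W\}$ contains $k$ and $S$, and it is closed under inverses by (I). So it equals $D$. Since $1\in W$, we get $W=D$.

(2) Eigenvectors of $b$ for distinct eigenvalues in $k$ are left independent over $D$. Hence $b-\lambda$ is invertible for all but at most $m$ values $\lambda\in k$. For $v\in D^m$, uncountability gives a nontrivial relation $\sum_i c_iv(b-\lambda_i)^{-1}=0$, with $c_i\in K$ and distinct $\lambda_i\in k$. Multiplying by $\prod_j(b-\lambda_j)$ shows that $v$ is annihilated by the nonzero polynomial $\sum_ic_i\prod_{j\ne i}(t-\lambda_j)$ in the operator $b$. ∎

## 3. Free algebras from resolvents

Let $E$ be a division ring. For $a\in E$ put $r(a)=(t-a)^{-1}\in E(t)$. A *resolvent product of length $n\geq 0$* is an expression

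$$w=u_0\,r(a_1)\,u_1\,r(a_2)\cdots r(a_n)\,u_n,\qquad a_j\in E,\quad u_j\in E^\times .$$

Its *type* is the sequence of conjugacy classes of $a_1,\dots,a_n$ in $E$. It is *rigid* if none of the equations

$$a_jx-xa_{j+1}=u_j\qquad(1\le j<n)$$

has a solution in $E$. These are Cohn's "metro equations" [Co].

**Proposition 3.1.** *A rigid product $w$ of length $n\ge1$ is not a sum of resolvent products of length at most $n$ whose types all differ from that of $w$.*

*Proof.* Put $R=E[t]$ and $S(a)=R/(t-a)R$. The right $R$-module $S(a)$ is $E$, with $t$ acting by left multiplication by $a$. Hence it is simple, and $S(a)\cong S(a')$ if and only if $a$ and $a'$ are conjugate.

*The module of a product.* For any resolvent product $w$, put $w_0=1$ and $w_j=w_{j-1}u_{j-1}r(a_j)$. Then $w_{j-1}R=w_j(t-a_j)R$. So the submodules $U_j=w_jR/R$ of $E(t)/R$ form a composition series

$$0=U_0\subset U_1\subset\dots\subset U_n=wR/R=:U(w),\qquad U_j/U_{j-1}\cong S(a_j).$$

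*If $w$ is rigid, the $U_j$ are the only submodules of $U(w)$.* Suppose that $U_{j+1}/U_{j-1}\to U_{j+1}/U_j$ splits. The class of $w_{j+1}$ in the quotient is killed by $t-a_{j+1}$. So for some $x\in E$,

$$(w_{j+1}-w_jx)(t-a_{j+1})\in w_j(t-a_j)R.$$

This says that $u_j-x(t-a_{j+1})\in(t-a_j)R$, that is, $u_j=a_jx-xa_{j+1}$. Rigidity therefore shows that none of these maps splits.

Let $T$ be a simple submodule of $U(w)$, and take $j$ minimal with $T\subseteq U_j$. If $j\ge2$, then $T$ splits $U_j/U_{j-2}\to U_j/U_{j-1}$. Hence $T=U_1$, and every nonzero submodule contains $U_1$. Repeating the argument in $U(w)/U_1$ proves the claim.

*Detecting the type.* Let $M$ be a module of finite length. Let $\operatorname{rad}M$ be the smallest submodule with semisimple quotient. Let $\kappa_jM$ be the smallest submodule such that $M/\kappa_jM$ has no composition factor $S(a_j)$. In both cases the allowed quotients form a class closed under submodules, quotients and finite direct sums. It follows that these operations preserve inclusions and finite sums of submodules. So does

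$$\Phi=\kappa_1\circ\operatorname{rad}\circ\,\kappa_2\circ\operatorname{rad}\circ\cdots\circ\operatorname{rad}\circ\,\kappa_n .$$

For the rigid product $w$ we have $\kappa_jU_j=U_j$ and $\operatorname{rad}U_j=U_{j-1}$. Thus $\Phi(U(w))=U_1\ne0$.

Let $w'$ be another product, with entries $a'_j$ and composition series $(U'_j)$. We always have $\operatorname{rad}U'_j\subseteq U'_{j-1}$. We also have $\kappa_jU'_j\subseteq U'_{j-1}$ whenever $a_j'$ is not conjugate to $a_j$. Hence $\Phi(U(w'))=0$ if $w'$ has length less than $n$, or has length $n$ and a different type.

If $w$ were a sum of such products, then $U(w)\subseteq\sum U(w')$, which gives $\Phi(U(w))=0$. This is a contradiction. ∎

**Lemma 3.2.** *If $\rho(a,d,b)=\infty$, then $ax-sxb=d$ has no solution $x\in D(s)$.*

*Proof.* The only solution in $D((s))$ is $x=\sum_{n\ge0}a^{-n-1}db^ns^n$. Suppose it lies in $D(s)$. Then $qx\in D[s]$ for some nonzero $q=\sum_{j=0}^mq_js^{m-j}$. Hence $\sum_jq_ja^{-n-j-1}db^{n+j}=0$ for all $n\ge n_0$, for some $n_0$. Put $n=n_0+i$ and cancel $b^n$:

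$$\sum_j\bigl(q_ja^{-n_0-j-1}\bigr)\,a^{-i}\,db^j=0\qquad(i\ge0).$$

By Lemma 2.1, the $db^j$ are left dependent over $C(a^{-1})=C(a)$. This is a contradiction. ∎

**Proposition 3.3.** *Suppose that $\rho(a,d,b)=\infty$. Put $E=D(\lambda,\mu,s_1,s_2)$ and*

$$\alpha=a+\lambda(b-a),\qquad\beta=a+\mu(b-a),\qquad x_i=r(\alpha)\,d\,r(s_i\beta)\,d\quad(i=1,2).$$

*Then $x_1,x_2$ freely generate a free $Z$-subalgebra of $E(t)$. For any involution $*$ of $D$, so do $x_1+x_1^*$ and $x_2+x_2^*$.*

*Proof.* At $(\lambda,\mu)=(0,1)$ the matrix $(\alpha^id\beta^j)$ becomes $(a^idb^j)$. A square submatrix that is invertible at this point is invertible over $D[[\lambda,\mu-1]]$. Its rows are then independent over $D[\lambda,\mu]$, and hence over $D(\lambda,\mu)$. So $\rho(\alpha,d,\beta)=\infty$. Interchanging $\lambda$ and $\mu$ gives $\rho(\beta,d,\alpha)=\infty$.

Apply Lemma 3.2 over $D(\lambda,\mu,s_{3-i})$. It shows that $\alpha x-xs_i\beta=d$ has no solution in $E$. The same holds for $s_i\beta x-x\alpha=d$, since with $y=s_ix$ this equation reads $\beta y-s_i^{-1}y\alpha=d$. Thus every word in $x_1,x_2$ is a rigid product.

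We have $x_i^*=d^*r(s_i\beta^*)d^*r(\alpha^*)$. The $s_1$-adic and $s_2$-adic valuations on $E$ are invariant under conjugation. Their values are $(0,0)$ on $\alpha,\alpha^*$, they are $(1,0)$ on $s_1\beta,s_1\beta^*$, and they are $(0,1)$ on $s_2\beta,s_2\beta^*$. So distinct words in the letters $x_1,x_2,x_1^*,x_2^*$ have distinct types.

Suppose that a nonzero noncommutative polynomial over $Z$ vanishes at one of the two pairs. Choose a monomial of maximal degree in it, and expand the relation into resolvent products. The corresponding word in $x_1,x_2$ occurs exactly once, with a nonzero coefficient. Every other term is no longer than this one and has a different type. This contradicts Proposition 3.1. ∎

The next lemma combines arguments from [GS], [BR2, Section 2] and [MM]. We include the proof in order to keep track of the involution.

**Lemma 3.4.** *Let $Z$ be uncountable, with prime field $\Pi$. Suppose that $x,y\in D(t_1,\dots,t_n)$ freely generate a free $\Pi$-algebra. Then $Z[\mathcal F]$ embeds in $D$. If $x,y$ are symmetric for an involution of $D$, the free generators can be taken symmetric.*

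*Proof.* The Magnus–Fox homomorphism $\Pi[\mathcal F]\to\Pi\langle\!\langle X,Y\rangle\!\rangle$, which sends the generators to $1+X$ and $1+Y$, is injective. Expanding in a new indeterminate $t_0$ therefore shows that $1+t_0x$ and $1+t_0y$ generate a copy of $\Pi[\mathcal F]$ in $D(t_0,\dots,t_n)$.

We remove the indeterminates one at a time. Suppose that $\Pi[\mathcal F]\subseteq E(t)$, where $Z$ is central in $E$. Write each of the countably many nonzero elements of $\Pi[\mathcal F]$ as $pq^{-1}$ with $p,q\in E[t]$. A nonzero polynomial has only finitely many central roots. So we can choose $\zeta\in Z$ at which none of these $p,q$ vanishes. Then $\Pi[\mathcal F]\subseteq E[[t-\zeta]]$, and evaluation at $\zeta$ embeds it in $E$. If there is an involution, choose $\zeta$ in its fixed subfield of $Z$, which is uncountable. Evaluation then preserves symmetry.

We now have an embedding $\Pi[\mathcal F]\to D$. Suppose that its extension to $Z[\mathcal F]$ kills some $f=\sum_{i=1}^lz_if_i\neq0$, with $z_i\in Z$, $f_i\in\Pi[\mathcal F]$ and $l$ minimal. Then $l\ge2$, and both $(z_i)$ and $(f_i)$ are independent over $\Pi$. Fix a bi-invariant order on $\mathcal F$. After a change of basis, we may assume that the $f_i$ have distinct leading group elements $g_i$.

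For $g\in\mathcal F$, the element $fgf_1-f_1gf$ lies in the kernel and has a shorter expression, so it is zero. Hence $f_2gf_1=f_1gf_2$, and so $g_2gg_1=g_1gg_2$ for all $g$. This makes $g_1^{-1}g_2$ a nontrivial central element of $\mathcal F$, which is impossible. ∎

**Proof of Theorem C.** By Proposition 3.3 and Lemma 3.4, every $\rho(a,d,b)$ is finite. Let $H$ be the monoid generated by nonzero commuting elements $a_1,\dots,a_r$, and let $b\neq0$. By (2.1), left multiplication by each $a_i$ is locally finite on the right $C(b)$-space $D$. So $\sum a_1^{i_1}\cdots a_r^{i_r}C(b)$ is finite-dimensional. By (2.1) again, $\sum_jC(H)b^j$ is finite-dimensional over $C(H)$. Thus $D$ is left algebraic over $C(H)$. The right-hand statement follows by symmetry. ∎

## 4. Left algebraic division rings

We first construct the substitute for a characteristic polynomial. Operators are written on the right.

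**Lemma 4.1.** *Let $Z\subseteq\Omega$ be fields with $Z$ uncountable. Let $W$ be an $\Omega$-space, let $0\ne v\in W$, and let $B$ be a finite-dimensional $Z$-space of locally finite $\Omega$-linear operators on $W$.*

*There is a polynomial $P(b,t)$ over $\Omega$, in $t$ and the coordinates of $b\in B$, which is monic in $t$ and has the following properties. For every field $\Omega'\supseteq\Omega$ and every $b\in\Omega'\otimes_ZB$:*

1. *substituting the operator $b$ for $t$ in $P(b,t)$ gives an operator that kills $v$;*
2. *every root of $P(b,t)$ in $\Omega'$ is an eigenvalue of $b$ on $\Omega'\otimes_\Omega W$.*

*Proof.* Let $T=\sum z_ib_i$, where $(b_i)$ is a basis of $B$ and the $z_i$ are indeterminates. The vectors $vT^j$ lie in $W[z]$.

Suppose they were independent over $\Omega(z)$. For each $n$, some nonzero minor in $\Omega[z]$ would witness the independence of the first $n$ of them. By (U), they would remain independent at some point with coordinates in $Z$. This contradicts local finiteness.

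So there is a monic $P\in\Omega(z)[t]$ of least degree with $vP(T)=0$. All the $vT^j$ then lie in $\Omega(z)\otimes W_0$ for some finite-dimensional $W_0\subseteq W$. They therefore lie in the noetherian $\Omega[z]$-module $W_0[z]$. It follows that some monic polynomial in $\Omega[z][t]$ annihilates $v$. Since $P$ divides it, Gauss's lemma gives $P\in\Omega[z][t]$. Specializing $z$ proves (1).

For (2), put $W_1=W_0+\sum W_0b_i$. Regard $t-T$ as a map from $W_0$ to $W_1$, given by a matrix over $\Omega[z,t]$. Let $\delta$ be any minor of size $\dim W_0$.

Each root of $P$ in $\overline{\Omega(z)}$ is an eigenvalue of $T$ with an eigenvector in $\overline{\Omega(z)}\otimes W_0$. So it is a root of $\delta$. Hence $P$ divides a power of $\delta$ in $\Omega(z)[t]$, and also in $\Omega[z][t]$ because $P$ is monic. Thus all these minors vanish at every zero $(b,\xi)$ of $P$ over $\Omega'$. This means that $\xi-b$ has a nonzero kernel on $\Omega'\otimes W_0$. ∎

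**Proof of Theorem D.** Put $C=C(a_1,\dots,a_r)$ and $K_0=Z[a_1,\dots,a_r]\subseteq K$. Since every $a_i$ lies in $C$, we have $K=C(C)$.

Regard $D^n$ as a left $K$-space. By Lemma 2.2, it has at most countable dimension, and every matrix in $M_n(D)$ acts on it locally finitely. The word "stable" will always refer to right multiplication. Since the $a_i$ commute, every finite subset of $D$ lies in a finite-dimensional $K_0$-stable subspace.

**Step 1.** *Let $N\subseteq D^n$ be a $K_0$-stable subspace of finite dimension $m$. Then $N$ is $K$-stable. Moreover, given a basis of $N$, there is $U\in GL_m(D)$ such that every $c\in K$ acts on $N$ by the matrix $A_c=UcU^{-1}\in M_m(K)$.*

Let $v_1,\dots,v_m$ be the basis. For $c\in K_0$, define $A_c\in M_m(K)$ by $v_ic=\sum_l(A_c)_{il}v_l$. Consider the matrix whose $i$th row is $(hv_i)_{h\in C^\times}$. Because $C$ commutes with $K$, each of its columns $y$ satisfies

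$$yc=A_cy\qquad(c\in K_0).$$

By Lemma 2.1 this matrix has rank $m$, so some $m$ of its columns form an invertible matrix $U$. Then $A_c=UcU^{-1}$ for $c\in K_0$. For every column $y$, the entries of $U^{-1}y$ commute with $K_0$, so they lie in $C$. In particular, $U^{-1}hU\in M_m(C)$ for all $h\in C^\times$.

Now let $c\in K$ be arbitrary and put $A_c=UcU^{-1}$. Since $c$ commutes with every $U^{-1}hU$, the matrix $A_c$ commutes with $C$. So $A_c\in M_m(K)$. For every column $y$ we have $yc=U(U^{-1}y)c=A_cy$. The columns with $h=1$ give $v_ic=\sum_l(A_c)_{il}v_l$, as required.

**Step 2: the spectrum.** Let $\Omega$ be an algebraic closure of $K$, and put $M=\Omega\otimes_KD$. This is an $\Omega$-space of at most countable dimension. The ring $D$ acts on it from the right by locally finite $\Omega$-linear operators.

By Step 1, $M$ is a directed union of finite-dimensional $K$-stable subspaces. Hence it is a direct sum of nonzero generalized eigenspaces for the right action of $K$:

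$$M=\bigoplus_{\sigma\in X}M_\sigma .$$

Here $X$ is an at most countable set of $Z$-embeddings $K\to\Omega$. It contains the inclusion $\iota$, and $1\otimes1\in M_\iota$.

We claim that distinct $\sigma,\tau\in X$ differ on $K_0$. Choose a finite-dimensional $K$-stable $N\subseteq D$ such that $\Omega\otimes N$ contains eigenvectors for both. Let $v\in D^m$ be a row listing a basis of $N$. The left $K$-span of $vK_0$ lies in $N^m$, so it is finite-dimensional. By Step 1 it is $K$-stable.

Thus for $c\in K$ we can write $vc=\sum_l\gamma_lvc_l$, with $\gamma_l\in K$ and $c_l\in K_0$. The same identity then holds with any vector of $\Omega\otimes N$ in place of $v$. Therefore $\sigma(c)=\sum\gamma_l\sigma(c_l)$ and $\tau(c)=\sum\gamma_l\tau(c_l)$. This proves the claim.

Call $a\in K$ *separating* if $\sigma\mapsto\sigma(a)$ is injective on $X$. By the claim and (U), some $Z$-linear combination of $a_1,\dots,a_r$ is separating.

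Fix any separating $a$. Let $N\subseteq D$ be any finite-dimensional $K$-stable subspace that contains $1$ and a finite generating set of $D$. With the notation of Step 1, put

$$m=\dim_KN,\qquad A=A_a=UaU^{-1},\qquad \chi(t)=\det(t-A)=\sum_i\chi_it^i\in K[t].$$

For $\sigma\in X$, write $\chi^\sigma=\sum_i\sigma(\chi_i)t^i$.

**Step 3.** *There are a finite set $\Lambda\subseteq X$ containing $\iota$ and integers $e_\sigma\ge1$ such that*

$$\prod_{\sigma\in\Lambda}\chi^\sigma(t)^{e_\sigma}=\prod_{\sigma\in\Lambda}(t-\sigma(a))^{me_\sigma}.\tag{4.1}$$

By Whitehead's lemma, $\operatorname{diag}(U,U^{-1})$ is a product of elementary matrices. Multiply the off-diagonal entry of each factor by $s$. This gives $G(s)\in GL_{2m}(D[s])$ with $G(0)=I$ and $G(1)=\operatorname{diag}(U,U^{-1})$. The matrix

$$b(s)=G(s)\operatorname{diag}(aI_m,0)\,G(s)^{-1}$$

is polynomial in $s$. It satisfies $b(0)=\operatorname{diag}(aI_m,0)$ and $b(1)=\operatorname{diag}(A,0)$.

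Let $B_0\subseteq K$ be the $Z$-span of $1$, $a$ and the entries of $A$. Let $B\subseteq M_{2m}(D)$ be the $Z$-span of $M_{2m}(B_0)$ and the coefficients of $b(s)$. Apply Lemma 4.1 to $B$ acting on $W=M^{2m}$, with $v=(1\otimes1,0,\dots,0)$. We compute the resulting polynomial $P$ in two ways.

*Along the path.* Over $\overline{\Omega(s)}$, the operator $b(s)$ is conjugate to $b(0)$. The latter is locally finite over $\Omega$, so all its eigenvalues lie in $\Omega$. By Lemma 4.1(2), all roots of the monic polynomial $P(b(s),t)$ lie in $\Omega$. So this polynomial does not depend on $s$, and

$$P(b(0),t)=P(b(1),t).\tag{4.2}$$

*On $M_{2m}(B_0)$.* Let $x$ be the generic element of $M_{2m}(B_0)$, with indeterminate coordinates $y$. Let $\sigma(x)$ be the matrix over $\Omega[y]$ obtained by applying $\sigma$ to the coefficients of its entries.

Each finite-dimensional $K$-stable subspace of $M$ has a full $K$-stable flag, and $K$ acts on each factor through an element of $X$. Hence every eigenvalue of $x$ on $\overline{\Omega(y)}\otimes W$ is a root of

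$$\Delta_\sigma=\det\bigl(t-\sigma(x)\bigr)$$

for some $\sigma\in X$.

The entries of $\sigma(x)$ are nonzero linear forms in pairwise disjoint sets of variables. So $\Delta_\sigma$ is the characteristic polynomial of a generic matrix, and it is irreducible over $\Omega(y)$. By Lemma 4.1(2), each monic irreducible factor of $P(x,t)$ shares a root with some $\Delta_\sigma$, and therefore equals it. Thus

$$P(x,t)=\prod_{\sigma\in\Lambda}\det\bigl(t-\sigma(x)\bigr)^{e_\sigma}\tag{4.3}$$

for a finite set $\Lambda\subseteq X$ and integers $e_\sigma\ge1$.

Both $b(0)$ and $b(1)$ lie in $M_{2m}(B_0)$. Substitute them in (4.3), use (4.2), and cancel the common power of $t$. This gives (4.1).

Finally, $v$ is an eigenvector of $aI_{2m}$ with eigenvalue $\iota(a)$. By Lemma 4.1(1) and (4.3), we have $\iota(a)=\sigma(a)$ for some $\sigma\in\Lambda$. Since $a$ is separating, $\iota\in\Lambda$.

**Step 4.** *We have $\Lambda=X$. In particular, $X$ is finite.*

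Put $M_\Lambda=\bigoplus_{\sigma\in\Lambda}M_\sigma$, and fix $\sigma\in\Lambda$. By (4.1), every root of $\chi^\sigma$ has the form $\tau(a)$ with $\tau\in\Lambda$. Since $a$ is separating, the operator $w\mapsto\sum_i\sigma(\chi_i)\,wa^i$ is injective on $M/M_\Lambda$.

Let $g\in N$. The Cayley–Hamilton theorem gives $\sum_i\chi_iga^i=0$ in $D$. Take a finite-dimensional $K$-stable subspace of $M_\sigma$, and choose a basis $w_1,\dots,w_l$ of it such that

$$w_jc\in\sigma(c)w_j+\sum_{j'<j}\Omega w_{j'}\qquad(c\in K).$$

Assume inductively that $w_{j'}g\in M_\Lambda$ for all $j'<j$. Then

$$0=\sum_i(w_j\chi_i)ga^i\equiv\sum_i\sigma(\chi_i)\,(w_jg)a^i\pmod{M_\Lambda}.$$

By the injectivity just noted, $w_jg\in M_\Lambda$. Hence $M_\Lambda g\subseteq M_\Lambda$.

The subring $\{g\in D:M_\Lambda g\subseteq M_\Lambda\}$ thus contains $Z$ and a generating set of $D$. By (I) it is closed under inverses, so it is all of $D$. Since $1\otimes1\in M_\Lambda$, we conclude that $M_\Lambda=M$.

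**Step 5.** *The element $a$ is algebraic over $Z$.*

Since $X$ is finite, we may enlarge $N$ so that every $\tau\in X$ occurs in $\Omega\otimes N$. Steps 3 and 4 apply to this $N$ as well. The set of roots of $\chi$ is now $Y=\{\tau(a):\tau\in X\}$. By (4.1), the roots of $\chi^\sigma$ lie in $Y$ for every $\sigma\in X$.

So every extension of any $\sigma\in X$ to an embedding $\Omega\to\Omega$ permutes $Y$. It therefore fixes the coefficients of

$$f(t)=\prod_{\xi\in Y}(t-\xi).$$

Taking $\sigma=\iota$ shows that these coefficients are purely inseparable over $K$. Hence $f^q\in K[t]$, where $q=1$ in characteristic $0$ and $q$ is a power of $p$ in characteristic $p$. Also $f(a)=0$, because $\iota\in X$. It remains to show that each coefficient $c$ of $f^q$ is algebraic over $Z$.

We have $\sigma(c)=c$ for all $\sigma\in X$. So right multiplication by $c$, minus the scalar $c$, is locally nilpotent on $M$. In other words, the derivation $\partial(u)=uc-cu$ is locally nilpotent on $D$.

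In characteristic $p$, we have $\partial^{p^j}(u)=uc^{p^j}-c^{p^j}u$. For large $j$ this vanishes on a finite generating set of $D$, so $c^{p^j}\in Z$.

In characteristic $0$, suppose that $\partial\ne0$. Choose $u$ with $\partial u\ne0$ and $\partial^2u=0$. Then $w=u(\partial u)^{-1}$ satisfies $\partial w=1$. Take a nontrivial relation $\sum\gamma_iw^i=0$ over $K$ of least degree. Since $\partial$ kills $K$, applying $\partial$ gives a nontrivial relation of smaller degree. This contradiction shows that $c\in Z$.

**Step 6: conclusion.** We have shown that every separating element is algebraic over $Z$. For any $c\in K$, the element $a+\zeta c$ is separating for all but finitely many $\zeta\in Z$. Hence $K$ is algebraic over $Z$.

Each $b\in D$ therefore satisfies a left relation over a finite extension $K_1\subseteq K$ of $Z$. Then $\sum_jK_1b^j$ is finite-dimensional over $Z$, so $b$ is algebraic over $Z$. ∎

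## 5. Proofs of Theorems A and B

**Proof of Theorem B.** Suppose that $D$ has no subfield of infinite transcendence degree over $Z$. Then there is a finite sequence $a_1,\dots,a_r$ of commuting elements, algebraically independent over $Z$, that cannot be extended. Its centralizer is algebraic over $Z(a_1,\dots,a_r)$. So under either hypothesis we have commuting elements $a_1,\dots,a_r$ whose centralizer $C$ is algebraic over its center $K$.

Assume that $D$ does not have property (F), and let $b\in D$. By Theorem C, the left $C$-space $\sum_jCb^j$ has a finite basis $1,b,\dots,b^{m-1}$. Right multiplication by $b$ is given in this basis by a matrix $T\in M_m(C)$.

Let $C_0$ be the division ring generated by $K$ and the entries of $T$. It is algebraic over its uncountable central subfield $K$. By Lemma 2.2, applied to $C_0$ with $k=K$, the rows $(1,0,\dots,0)T^j$ are dependent over $K$. Equivalently, the powers of $b$ are left dependent over $K$.

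Thus $D$ is left algebraic over $K$, and Theorem D shows that $D$ is algebraic over $Z$. ∎

The algebraically closed case of the next lemma is due to Bell [Be].

**Lemma 5.1.** *Let $A$ be a countably generated right noetherian domain over an uncountable field $k$, and let $L$ be a field with $k\subseteq L\subseteq Q(A)$. Then $L$ has finite transcendence degree over $k$. If $k$ is algebraically closed, then $L$ is finitely generated over $k$.*

*Proof.* It suffices to prove that $L$ is finitely generated when $k$ is algebraically closed or $L/k$ is purely transcendental. Write $A=A_0\otimes_{k_0}k$, where $k_0$ is a countable subfield containing the structure constants of a basis of $A$. The field $k$ has infinite transcendence degree over each of its countable subfields. So in both cases, every countable field $L_0$ with $k_0\subseteq L_0\subseteq L$ embeds in $k$ over $k_0$.

An infinite strictly ascending sequence of finitely generated right ideals of $A\otimes_kL$ would come from one in $A_0\otimes_{k_0}L_0$, for some such $L_0$. Extending scalars along $L_0\to k$ would give one in $A$. Hence $A\otimes_kL$ is right noetherian, and so is its localization $Q(A)\otimes_kL$.

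The latter ring is a free left module over $L\otimes_kL$, so $L\otimes_kL$ is noetherian. A strictly ascending chain of intermediate fields $L_i$ gives strictly ascending ideals $\ker(L\otimes_kL\to L\otimes_{L_i}L)$. Therefore $L/k$ is finitely generated. ∎

**Proof of Theorem A.** Let $D\subseteq Q(A)$ be a division subalgebra that is finitely generated over $k$ and does not have property (F). By Lemma 5.1 and Theorem B, $D$ is algebraic over its center $Z$. A maximal subfield $L$ of $D$ is finitely generated over $k$, so $[L:Z]<\infty$. The double centralizer theorem gives $[D:Z]=[L:Z]^2<\infty$. ∎

The same argument answers the question of [BDS] for uncountable algebraically closed $k$. Let $A$ be a finitely generated noetherian domain over $k$, and suppose that $Q(A)$ is left algebraic over a subfield. Then it is left algebraic over a maximal subfield, which is finitely generated by Lemma 5.1. By Theorem D this subfield is finite over the center, so $A$ is PI.

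**Corollary 5.2.** *Let $A$ be a finitely generated domain over an arbitrary uncountable field. Suppose that $A$ is right noetherian or has finite Gelfand–Kirillov dimension. Then $Q(A)$ either is algebraic over its center or has property (F).*

*Proof.* In the first case, subfields of $Q(A)$ have finite transcendence degree by Lemma 5.1. In the second case $A$ is an Ore domain, and by a theorem of Zhang [Zh] the transcendence degree of a subfield of $Q(A)$ over the base field is at most $\operatorname{GKdim}A$. Apply Theorem B. ∎

## 6. Locally indicable groups

Here subfields can have infinite transcendence degree. We use the Perron–Frobenius theorem to produce a commutative centralizer instead.

**Proof of Theorem E.** Passing to a subgroup, we may assume that $G=\langle g_1,\dots,g_e\rangle$ is finitely generated and not virtually abelian. The conclusion is proved in [FGS, Propositions 3.1 and 3.3] when $G$ contains a free monoid of rank two, and when a two-generator subgroup of $G$ maps onto a torsion-free nilpotent group of class two. Assume that neither happens.

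*Virtually abelian quotients.* Put $G_0=G$, and let $G_{m+1}$ be the preimage in $G_m$ of the torsion subgroup of $G_m/[G_m,G_m]$. A finitely generated group with no free submonoid of rank two has a finitely generated derived subgroup [LMR, Corollary 3]. Hence every $G_m$ is finitely generated, and $\Gamma_m=G/G_m$ is poly-(infinite cyclic).

A polycyclic group with no free submonoid of rank two is virtually nilpotent [Ro]. By our assumptions, $\Gamma_m$ is therefore virtually abelian. It follows that $G_m\ne1$ for all $m$. By local indicability, $\Gamma_m$ has Hirsch length at least $m$.

Let $T_m$ be the centralizer in $\Gamma_m$ of an abelian normal subgroup of finite index. It is torsion-free and its center has finite index, so it is abelian by Schur's theorem. Thus $T_m$ is a self-centralizing abelian normal subgroup, of finite index $n_m$. Its rank is at least $m$, and at most $en_m$ by Schreier's bound. So $n_m\to\infty$.

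The division ring $D_m=Q(k[\Gamma_m])$ is a crossed product of the field $Q(k[T_m])$ with the faithfully acting group $\Gamma_m/T_m$. So it has degree $n_m$ over its center.

*A commutative centralizer.* Put $a=\sum_i(g_i+g_i^{-1})$. Its reduced characteristic polynomial $\chi$ in $D_m$ is the characteristic polynomial of right multiplication by $a$ on the free left $k[T_m]$-module $k[\Gamma_m]$. We have $\chi=f^l$, where $f$ is the minimal polynomial of $a$ over the center. By Gauss's lemma, $f\in k[T_m][t]$.

The augmentation $k[T_m]\to k$ sends $\chi$ to the characteristic polynomial of the adjacency matrix of a connected $2e$-regular Cayley multigraph of $\Gamma_m/T_m$. By the Perron–Frobenius theorem, $2e$ is a simple root of that polynomial. Since $\operatorname{char}k=0$, we get $l=1$. So $a$ has degree $n_m$ over the center of $D_m$. It therefore generates a maximal subfield, and its centralizer in $D_m$ is commutative.

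*Passing to a limit.* Let $\pi$ be the natural map from $k[G]$ to a nonprincipal ultraproduct of the $D_m$. Let $A$ be its image, and let $D'$ be the division ring generated by $A$. The canonical involution descends to $A$. The centralizer $K$ of $\pi(a)$ in $D'$ is commutative.

A central element of $D'$ commutes with all the $\pi(g_i)$, so it is represented by central elements of the $D_m$. Since $n_m\to\infty$, the element $\pi(a)$ is transcendental over the center of $D'$. By Theorem D, $D'$ is not left algebraic over $K$. By Lemma 2.2(2), it has uncountable left dimension over $K$. So the left $K$-span $KA$ of $A$ is a proper subspace of $D'$.

*Case 1: $A$ is right Ore.* Then $D'=Q(A)$, and the involution extends to $D'$. Choose $d,b\in A$ with $db^{-1}\notin KA$. If $d,db,db^2,\dots$ were dependent over $K$, their span would be finite-dimensional and would contain $db^{-1}$ by (I). Hence $\rho(\pi(a),d,b)=\infty$.

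Lift $d$ and $b$ to $k[G]$. Using $a$ and these lifts, define $x_1+x_1^*$ and $x_2+x_2^*$ in $k(G)(\lambda,\mu,s_1,s_2,t)$ by the formulas of Proposition 3.3. Their expansions in $t^{-1}$ lie in $k[G][\lambda,\mu,s_1,s_2][[t^{-1}]]$. The map $\pi$ sends these expansions to those of the free pair that Proposition 3.3 gives for $D'$. So the lifted pair is free too, and Lemma 3.4 finishes the proof.

*Case 2: $A$ is not right Ore.* Choose nonzero $x,y\in A$ with $xA\cap yA=0$. Then $xx^*$ and $yy^*$ are nonzero and generate right ideals with zero intersection. By Jategaonkar's lemma [Ja], they freely generate a free algebra. If $\tilde x,\tilde y\in k[G]$ lift $x,y$, then $\tilde x\tilde x^*$ and $\tilde y\tilde y^*$ form a symmetric free pair in $k[G]$. Lemma 3.4 again finishes the proof. ∎
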